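\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\mQ{{\mathbb Q}}
\def\mC{{\mathbb C}}
\def\mZ{{\mathbb Z}}
\def\mH{{\mathbb H}}
\def\cX{{\mathcal X}}
\def\e{\varepsilon}
\def\db{\bar\partial}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\Vol{\operatorname{Vol}}

\begin{document}

\title{Einstein Desingularizations and $\mQ$-Gorenstein Smoothings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational blow-down of a K\"ahler--Einstein orbifold surface of negative scalar curvature can be realized by nearby Einstein metrics if and only if it can be realized by a $\mQ$-Gorenstein smoothing. All such Einstein metrics are K\"ahler. No assumption is made on the obstruction space.
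\end{abstract}

\maketitle

\section{Introduction}

Fintushel and Stern obtained the Horikawa surface $H(n)$ by rationally blowing down two chains of spheres in the elliptic surface $E(n)$ \cite{FS}, and Lee and Park realized this surgery by a $\mQ$-Gorenstein smoothing \cite{LP}. If only one chain is blown down, the resulting manifold $Y(n)$ violates the Noether inequality, and there is no smoothing. More generally, let $X$ be a projective surface with singularities of class $T$ \cite{KSB}. Replacing each singularity by the Milnor fiber of its local $\mQ$-Gorenstein smoothing gives a smooth $4$-manifold $M_X$ with $2\chi+3\tau=K_X^2$. To make this surgery complex analytic one has to overcome obstructions in $H^2(T^0_X)$.

In this article we study the same surgery for Einstein metrics. If $K_X$ is ample, then $X$ has a K\"ahler--Einstein orbifold metric. The Milnor fibers have Ricci-flat ALE metrics \cite{Kr,Su}, and gluing them in gives approximately Einstein metrics on $M_X$. Are there true Einstein metrics, of arbitrary holonomy, which converge to $X$? This is a case of Anderson's question of which Einstein orbifolds are limits of Einstein manifolds \cite{An2}. The conditions on the curvature at the singular points found by Biquard \cite{Bi} and Ozuch \cite{Oz1,Oz2} hold for every K\"ahler--Einstein orbifold, so they give no information. A $\mQ$-Gorenstein smoothing is known to be sufficient \cite{BR,So}. We prove that it is necessary.

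The closest earlier result is the theorem of LeBrun and Ozuch \cite{LO} that, for \emph{positive} Einstein constant, the desingularizing metrics are eventually K\"ahler. Their proof rests on Wu's criterion $\det W^+>0$. For negative Einstein constant this determinant has the opposite sign, and the complex deformations of $X$ may be obstructed to high order. When $X$ is smooth, one can use the real analytic structure of the Einstein moduli space \cite{Koi} together with LeBrun's Seiberg--Witten estimate \cite{Le}. The difficulty lies in the degeneration.

Our argument, given in Section~3, goes as follows. An Einstein metric close to $X$ determines an almost complex structure. If its Nijenhuis tensor is not zero, the Einstein equation makes it almost orthogonal to all of its own variations. We correct the structure so that it is integrable near the singular points, and we show that it is a Milnor fiber there. After passing to a cyclic branched cover, simultaneous resolution turns the degenerating sequence into a smoothly convergent sequence of almost complex structures on one fixed surface. In Section~2 we show, by Kuranishi theory and curve selection, that such a sequence cannot exist. The result is the following.

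\begin{theorem}\label{main}
Let $X$ be a normal projective surface with quotient singularities and ample canonical class, equipped with its K\"ahler--Einstein orbifold metric. Let $(M_j,g_j)$ be closed oriented $4$-manifolds with
\[\Ric(g_j)=-g_j,\qquad (2\chi+3\tau)(M_j)=K_X^2,\]
which converge to $X$ in the Gromov--Hausdorff sense, compatibly with the orientations. Then $g_j$ is K\"ahler for all large $j$. Such a sequence exists if and only if $X$ admits a $\mQ$-Gorenstein smoothing.
\end{theorem}

The numerical hypothesis holds whenever $M_j=M_X$. It says that no self-dual Weyl curvature is lost in the limit, which is the admissibility condition of \cite{LO}. The theorem makes no claim about sequences which do lose such curvature.

Let $\bar X_n$ and $\bar Y_n$ be the canonical models of the surfaces obtained from the elliptic surface $E(n)$ of \cite{LP} by contracting two chains and one chain, respectively.

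\begin{corollary}\label{cor1}
Let $n\ge4$. The orbifold $\bar X_n$ is an oriented limit of Einstein metrics on $H(n)$, and every such sequence is eventually K\"ahler. The orbifold $\bar Y_n$ is not an oriented limit of Einstein metrics on $Y(n)$.
\end{corollary}

Both orbifolds are K\"ahler--Einstein, and apart from rational double points both have only singularities of type $\frac1{(n-2)^2}(1,n-3)$. So the obstruction is a global one. The theorem also gives a gap in LeBrun's inequality $\Vol\ge 2\pi^2c_1^2$.

\begin{corollary}\label{cor2}
For every $D>0$ there is $\delta>0$ with the following property. Let $g$ be a metric with $\Ric=-g$ and diameter at most $D$ on a closed symplectic $4$-manifold $M$ with $b^+>1$. Then either $g$ is K\"ahler, or $\Vol(M,g)\ge2\pi^2c_1^2(M)+\delta$.
\end{corollary}

\section{Einstein desingularization}

In this section we collect the results that we quote, and then prove the statement in deformation theory on which our argument rests. Throughout, $X$ is as in Theorem~\ref{main}, and its orbifold metric satisfies $\Ric=-g$ \cite{Kob}. Manifolds are connected, and $\Delta=-\nabla^*\nabla$.

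\medskip
\noindent{\bf Definition.} A sequence $(M_j,g_j)$ satisfying the hypotheses of Theorem~\ref{main} is called an \emph{Einstein desingularization} of $X$.
\medskip

The letters $c,C$ denote positive constants independent of $j$. We write $A\asymp B$ for $cB\le A\le CB$.

\begin{proposition}[\cite{An1,BKN,CC,CN,LY}]\label{conv}
Let $(M_j,g_j)$ be closed $4$-manifolds with $\Ric=-g_j$, diameter at most $C$ and volume at least $c$. (The last two conditions hold if the sequence converges to $X$.)
\begin{enumerate}
\item We have $\int|\Rm|^2\le C$. A subsequence converges to an Einstein orbifold with isolated singularities. The volumes converge, and the convergence is smooth on compact subsets of the regular part.
\item Balls of radius $t\le1$ have volume $\asymp t^4$, and the Sobolev constants are bounded. The Green kernels of $1-\Delta$ and $2-\Delta$ satisfy $G\asymp d^{-2}$ and $|\nabla G|\le Cd^{-3}$.
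\item There is $\e_0>0$ such that, if $t\le1$ and $\int_{B(x,t)}|\Rm|^2\le\e_0$, then on $B(x,t/2)$ we have $|\nabla^k\Rm|\le C_kt^{-2-k}$ and the injectivity radius is at least $ct$.
\end{enumerate}
\end{proposition}

We use (1) to identify compact subsets of the regular part $X_{\rm reg}$ with subsets of $M_j$. Compatibility with the orientations refers to these identifications.

\begin{proposition}[\cite{DS,So}]\label{kahler}
The surface $X$ has an Einstein desingularization by K\"ahler metrics, whose complex structures converge to that of $X$ on $X_{\rm reg}$, if and only if it has a $\mQ$-Gorenstein smoothing.
\end{proposition}

\begin{proof}
In a $\mQ$-Gorenstein smoothing, $K^2$ is constant and the nearby fibers have ample canonical class. Their K\"ahler--Einstein metrics converge to $X$ by \cite[Theorem 1.2]{So}, since $X$ is log terminal.

Conversely, by \cite[Theorem 1.2]{DS}, for some $m$ the $m$-canonical images of a subsequence of the $M_j$ converge as cycles to a normal variety. This variety is $X$, with multiplicity one. So $X$ lies in the closure of the constructible set of smooth $m$-canonical surfaces in a Chow variety. Choose a curve through $X$ whose general point is in this set. Since $X$ is normal, it gives a flat family $\cX$ with central fiber $X$ \cite[III.9.11]{Ha}. After shrinking the base, $mK_{\cX}$ is linearly equivalent to the hyperplane class away from $X$. As $X$ is an irreducible Cartier divisor, $mK_{\cX}$ is Cartier.
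\end{proof}

\begin{proposition}[\cite{Li}]\label{lisca}
Let $U$ be a compact symplectic $4$-manifold whose symplectic form is positive on the planes of a positive contact structure on $\partial U$. If $\partial U$ has a metric of positive scalar curvature, then $b^+(U)=0$.
\end{proposition}

We also use the following identity for a compactly supported section $\psi$ of a bundle with a unitary connection over an almost Hermitian $4$-manifold. It follows from Stokes' theorem applied to $\langle\nabla\psi,\psi\rangle\wedge\omega$.
\begin{equation}\label{BK}
\begin{gathered}
\|\nabla^{1,0}\psi\|_{L^2}^2-\|\nabla^{0,1}\psi\|_{L^2}^2=\int\langle i\Lambda F\psi,\psi\rangle+E,\\
|E|\le C\int|d\omega||\nabla\psi||\psi|.
\end{gathered}
\end{equation}

Let $N(J)$ denote the Nijenhuis tensor of an almost complex structure $J$. The next theorem says that, near an integrable structure, $N(J)$ cannot be detected by a functional which almost annihilates the image of $dN_J$. The Kuranishi space is allowed to be singular or non-reduced.

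\begin{theorem}\label{kur}
Let $Z$ be a compact complex manifold, and let $J_j$ be almost complex structures converging in $C^\infty$ to that of $Z$. Suppose that $\|N(J_j)\|_{C^3}\le C\e_j$, where $\e_j>0$ and $\e_j\to0$. Then there is no bounded sequence of real-linear functionals $\ell_j:C^0(\Lambda^2T^*Z\otimes TZ)\to\mC$ such that
\begin{enumerate}
\item $|\ell_j(N(J_j))|\ge c\e_j$, and
\item $|\ell_j(dN_{J_j}(\dot J))|\le C\e_j\|\dot J\|_{C^2}$ for every variation $\dot J$ of $J_j$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that the $\ell_j$ exist. Represent $J_j$ by $\phi_j\in\Omega^{0,1}(T_Z)$. By Kuranishi's slice lemma \cite{Ku}, which does not use integrability, we may assume that $\db^*\phi_j=0$ after applying diffeomorphisms which tend to the identity in $C^{4,\alpha}$. Then $\phi_j\to0$ in $C^{3,\alpha}$, we have $\|N(J_j)\|_{C^{2,\alpha}}\le C\e_j$, and (1) and (2) still hold.

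Put $\mathcal M(\phi)=\db\phi+\frac12[\phi,\phi]$. The Nijenhuis tensor is the image of $\mathcal M(\phi)$ under an injective bundle map depending smoothly on $\phi$. Let $\mH$ be the harmonic projection, let $\mathcal G$ be the Green operator, and put $y(\phi)=\db\db^*\mathcal G\mathcal M(\phi)$. The Bianchi identity $\db\mathcal M+[\phi,\mathcal M]=0$ gives
\[(1+\db^*\mathcal G[\phi,\cdot\,])\mathcal M=\mH\mathcal M+y .\]
The operator on the left is invertible on $C^{2,\alpha}$ for small $\phi$. Hence
\[N=T(\phi)(\mH\mathcal M+y)\]
for a smooth family of bounded operators $T(\phi):C^{2,\alpha}\to C^0$.

By the inverse function theorem, $x=\mH\phi$ and $y$ are holomorphic coordinates near $0$ on $\ker\db^*\subset C^{3,\alpha}$. Write $\mH\mathcal M=f(x,y)$. The map $f$ is holomorphic, takes values in $H^2(T_Z)$, and vanishes to second order at $0$. Put $m_j=\ell_j\circ T(\phi_j)$. Since $|y_j|+|f(x_j,y_j)|\le C\e_j$, conditions (1) and (2) give
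\begin{gather*}
|m_j(y_j+f(x_j,y_j))|\ge c\e_j,\\
|m_j(\dot y+df_{(x_j,y_j)}(\dot x,\dot y))|\le C\e_j(|\dot x|+|\dot y|).
\end{gather*}
Taking $\dot x=0$, we see that $m_j$ tends to zero in norm on the space of the variable $y$. Let $f_0(x)=f(x,0)$. Then $f(x_j,y_j)=f_0(x_j)+o(\e_j)$ and $|\partial_xf(x_j,y_j)-df_0(x_j)|\le C\e_j$. Therefore
\[|f_0(x_j)|\asymp|m_j(f_0(x_j))|\asymp\e_j,\qquad |m_j\circ df_0(x_j)|\le C\e_j .\]

Restrict $m_j$ to $H^2(T_Z)$. Then the points $(x_j,m_j)$ lie in the finite dimensional semianalytic set
\[|m|\le C,\qquad |m(f_0(x))|\ge c|f_0(x)|>0,\qquad |m\circ df_0(x)|\le C|f_0(x)| .\]
By the curve selection lemma, this set contains, for $t>0$, a real analytic arc $(x(t),m(t))$ with $x(0)=0$. Write $f_0(x(t))=t^kv+O(t^{k+1})$ with $v\ne0$ and $k\ge1$. The second inequality gives $m(0)v\ne0$. So $m(t)\frac d{dt}f_0(x(t))$ has order exactly $k-1$. By the third inequality it has order at least $k$, which is a contradiction.
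\end{proof}

\section{A construction of the complex structure}

Let $(M_j,g_j)$ be an Einstein desingularization of $X$. We always take $j$ large, and we usually omit it from the notation. We begin with a function which measures the scale of the curvature.

\begin{lemma}\label{scale}
There are smooth functions $r>0$ and $\varphi$ on $M$ with the following properties.
\begin{enumerate}
\item $r\le C$, $|\nabla^kr|\le C_kr^{1-k}$, $|\nabla^k\Rm|\le C_kr^{-2-k}$, and the injectivity radius is at least $cr$.
\item $r$ is bounded below on each compact subset of $X_{\rm reg}$, and each singular point is a limit of points at which $r\to0$.
\item $\int r^{-3}\le C$.
\item $e^\varphi\asymp r^5$, $|\nabla^k\varphi|\le C_kr^{-k}$ for $k\ge1$, and $\Delta\varphi\ge cr^{-2}-5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho(x)$ be the largest $t\le1$ with $\int_{B(x,t)}|\Rm|^2\le\e_0$. This function is $1$-Lipschitz. Smoothing it at its own scale gives $r\asymp\varrho$ satisfying (1) and (2).

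Choose disjoint balls $B(y_\alpha,\varrho_\alpha)$ with $\varrho_\alpha=\varrho(y_\alpha)$ successively, each radius being at most twice the infimum of those still available. Each ball has energy $\e_0$ or radius $1$, so the process stops after at most $C$ steps. Every ball $B(x,\varrho(x))$ meets a chosen ball with $\varrho_\alpha\le2\varrho(x)$. Hence
\[r\asymp\min_\alpha\,(d(\cdot,y_\alpha)+\varrho_\alpha),\]
which gives (3).

Let $H$ solve $(1-\Delta)H=r^{-3}$. By Proposition~\ref{conv}(2), we have $H\ge c/r$ and
\[H(x)\le C\sum_\alpha\int\frac{dy}{d(x,y)^2(d(y,y_\alpha)+\varrho_\alpha)^3}\le\sum_\alpha\frac C{d(x,y_\alpha)+\varrho_\alpha}\le\frac C{r(x)}.\]
Put $\varphi=-5\log H$. Then $\Delta\varphi\ge5r^{-3}/H-5$. The bounds on the derivatives follow from interior estimates on balls of radius $cr$.
\end{proof}

From now on, for a tensor $T$, the notation $T=O(\delta r^b)$ means that $|\nabla^kT|\le C_k\delta r^{b-k}$ for all $k\ge0$.

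Let $R=W^+-\frac13I$ be the curvature operator on $\Lambda^+$. It has trace $-1$, and on $X$ its eigenvalues are $-1,0,0$. Since $g$ is Einstein, the curvature of the bundle $\Lambda^+$ is self-dual and is identified with $R$. The Chern--Weil formula and Derdzi\'nski's Weitzenb\"ock formula \cite{Der} read
\begin{equation}\label{weitz}
\int|R|^2=2\pi^2(2\chi+3\tau),\qquad \Delta R=-6R-6R^2+2(|R|^2-1)I .
\end{equation}
Put
\[\e=\e_j=\sup_M|\nabla R| .\]

\begin{lemma}\label{acs}
We have $\e\le C\|\nabla R\|_{L^2}\to0$. The lowest eigenvalue of $R$ is simple and tends uniformly to $-1$. Its eigenspace is spanned by the fundamental form $\omega$ of an orthogonal almost complex structure $J$, which converges to that of $X$ on $X_{\rm reg}$.
\end{lemma}

\begin{proof}
By hypothesis $\int_M|R|^2=2\pi^2K_X^2=\int_X|R|^2$. So the measures $|R|^2dV$ do not concentrate at the singular points. By \eqref{weitz} we have $\Delta|R|\ge-C|R|^2$, since $|R|^2\ge\frac13$. Moser iteration then gives $|R|\le C$. By bounded convergence, $\|\nabla R\|^2_{L^2}=-\int\langle\Delta R,R\rangle\to0$.

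When $\nabla$ is commuted with $\Delta$ on sections of $\operatorname{End}\Lambda^+$, only $\Ric$, the curvature of $\Lambda^+$ and its divergence appear. The divergence is zero by self-duality. Hence $\Delta|\nabla R|\ge-C|\nabla R|$, and Moser iteration gives $\e\le C\|\nabla R\|_{L^2}$. It follows that the eigenvalues of $R$ tend uniformly to $-1,0,0$.

It remains to see that the lowest eigenline is orientable. It is oriented over compact subsets of $X_{\rm reg}$. Take a cut-off function which vanishes near the singular points, equals $1$ outside their $\delta$-neighborhoods, and has energy at most $C\delta^2$. It defines an odd function on the orientation cover of the eigenline, with Rayleigh quotient at most $C\delta^2$. If this cover were connected, it would have bounded diameter and $\Ric=-g$, so its first eigenvalue would be at least $c$. This is impossible for small $\delta$.
\end{proof}

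If $\e=0$, then $\omega$ is parallel and $g$ is K\"ahler. So we assume, passing to a subsequence, that $\e>0$ for all $j$, and we seek a contradiction.

Let $K=\Lambda^{2,0}$, with the connection induced from $\Lambda^+$, and let $\Omega$ be the tautological $K^{-1}$-valued $(2,0)$-form. We write $d$ also for covariant exterior derivatives. For a suitable normalization of the metric on $K$, there is a $K$-valued $1$-form $a$ with
\[\nabla\omega=a\otimes\Omega+\bar a\otimes\bar\Omega,\qquad\nabla\Omega=-\bar a\otimes\omega .\]
Let $R'$ be the restriction of $R$ to $\omega^\perp$, and let $h$ be its trace, so that $R\omega=-(1+h)\omega$. The Gauss and Codazzi equations of the splitting of $\Lambda^+$ are
\begin{equation}\label{struct}
\varpi:=iF_K=(1+h)\omega+a*\bar a,\qquad da=q\,\Omega+c_0h\,\bar\Omega .
\end{equation}
Here $*$ denotes a universal bilinear expression, $c_0\ne0$ is a constant, and $q\in\Gamma(K^2)$ represents the trace-free part of $R'$. The essential point is that $da$ has no $(1,1)$-part.

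\begin{lemma}\label{est}
We have $a,q=O(\e)$ and $h,\ a^{0,1},\ \varpi-\omega=O(\e^2)$. Moreover
\[\Big|\int_Ma\wedge d\Omega\Big|\ge c\e^2 .\]
\end{lemma}

\begin{proof}
Interior estimates give $\nabla R=O(\e)$, and so $a=O(\e)$. The form $da$ is self-dual. Hence
\[\|R'\|_{L^2}^2\le C\int da\wedge d\bar a=C\Big|\int a\wedge F_K\wedge\bar a\Big|\le C\|a\|_{L^2}^2 .\]
Let $\Pi$ be the projection onto $\omega$, and put $S=R+\Pi$. Then $|S|\asymp|R'|$, and $|\Delta R|\le C|S|$ by \eqref{weitz}. Since $|\nabla S|\le C\e$ and $\|S\|_{L^2}\le C\e$, we get $R'=O(\e)$. Also
\[\|\nabla R\|_{L^2}^2=-\int\langle\Delta R,S\rangle-\int\langle\nabla R,\nabla\Pi\rangle\le C\|a\|_{L^2}^2+C\|\nabla R\|_{L^2}\|a\|_{L^2}.\]
By Lemma~\ref{acs}, it follows that $\|a\|_{L^2}\ge c\e$.

Evaluating the Weitzenb\"ock formula on the eigenvector $\omega$ gives
\[\Delta h=2h+O(\e^2).\]
By Proposition~\ref{conv}(2) and interior estimates, $h$ and $dh$ are $O(\e^2)$. The component along $\omega$ of the Bianchi identity of $\Lambda^+$ is $d((1+h)\omega)=R'*a$. Thus $d\omega=O(\e^2)$. Since $d\omega=2\operatorname{Re}(a^{0,1}\wedge\Omega)$, we get $a^{0,1}=O(\e^2)$. Finally, $a\wedge d\Omega=-a\wedge\bar a\wedge\omega$ is a non-zero constant multiple of $(|a^{1,0}|^2-|a^{0,1}|^2)dV$.
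\end{proof}

Next we turn to the singular points. Fix $m\ge2$ such that $mK_X$ is Cartier and very ample. Fix a section $s$ of $mK_X$ whose zero curve is smooth and lies in $X_{\rm reg}$. Around each singular point choose a holomorphic chart $\mC^2/\Gamma$, with $\Gamma\subset U(2)$ and coordinate $z$. For a small constant $\rho$, to be fixed in the next proof, let $U_t\subset M$ be the small compact region bounded by the hypersurface $|z|=t\rho$. We may assume that $s\ne0$ on $|z|\le11\rho$. All constructions on $U_t$ are made at every singular point.

\begin{proposition}\label{integ}
There is an almost complex structure $J'=J+O(\e r^{1/2})$ which is integrable on $U_8$ and equal to $J$ outside $U_9$.
\end{proposition}

\begin{proof}
In this proof we use the Hermitian connection $\nabla-\frac12J\nabla J$, whose torsion is $O(\e)$. For $\phi\in\Omega^{0,1}(T^{1,0})$, the graph of $\phi$ over $T^{0,1}$ is involutive if and only if
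\begin{equation}\label{MC}
N_0+D\phi+Q(\phi)=0 .
\end{equation}
Here $N_0=O(\e)$, $D\phi(u,v)=(\nabla_u\phi)v-(\nabla_v\phi)u$, and $Q(\phi)$ is the sum of a term $\phi*\nabla\phi$ and of terms of degree one to three in $\phi$ with coefficients $O(\e)$.

Let $\psi\in\Omega^{0,2}(T^{1,0})$ have compact support in $U_{10}$. As $\psi$ has top antiholomorphic degree, $|\nabla^{1,0}\psi|\le C|D^*\psi|+C\e|\psi|$. Apply \eqref{BK} to $e^{\varphi/2}\psi$ and the unitary connection $\tilde\nabla=\nabla+\frac12(\db\varphi-\partial\varphi)$. We have $\tilde\nabla^{1,0}(e^{\varphi/2}\psi)=e^{\varphi/2}\nabla^{1,0}\psi$. The contraction of the Riemann tensor with $\omega$ is $R\omega$, which is bounded; in particular $W^-$ does not appear. Hence
\[i\Lambda\tilde F\ge\tfrac12\Delta\varphi-C-C\e r^{-1}.\]
On $U_{10}$ we have $r\le C\rho$, with $C$ independent of $\rho$. We fix $\rho$ so small that the right side is at least $cr^{-2}$ there. The error term in \eqref{BK} can be absorbed, and we obtain
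\[\int r^3|\psi|^2\le C\int e^\varphi|D^*\psi|^2 .\]

By the Riesz representation theorem, for each $f$ there is a solution $\psi$ of $D(e^\varphi D^*\psi)=f$ on $U_{10}$, linear in $f$, with $\int r^3|\psi|^2\le C\int r^{-3}|f|^2$. This equation is elliptic. Let $\eta$ be a cut-off function equal to $1$ on $U_8$ and supported in $U_9$. Put
\[Pf=\eta\, e^\varphi D^*\psi,\qquad \|T\|_k^2=\sum_{l\le k}\int_{U_{10}}r^{2l-5}|\nabla^lT|^2 .\]
Then $DPf=f$ on $U_8$. Summing the interior estimates over a cover by balls of radius $cr$ with bounded overlap, we get $\|Pf\|_{k+1}\le C_k\|rf\|_k$.

The Sobolev embedding on these balls gives $|\nabla^lT|\le Cr^{1/2-l}\|T\|_{l+3}$. Therefore, for small $\phi$ and $\phi'$,
\[\|rQ(\phi)-rQ(\phi')\|_5\le C(\e+\|\phi\|_6+\|\phi'\|_6)\|\phi-\phi'\|_6 .\]
Also $\|rN_0\|_5\le C\e$ by Lemma~\ref{scale}(3). So $\phi\mapsto-P(N_0+Q(\phi))$ has a fixed point with $\|\phi\|_6\le C\e$. It solves \eqref{MC} on $U_8$. The corresponding $\psi$ satisfies a quasilinear equation which is elliptic because $\phi$ is small. Elliptic regularity on the same balls shows that $\phi$ is smooth and $\phi=O(\e r^{1/2})$.
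\end{proof}

We regard $U_8$ as a complex surface by means of $J'$. The closed form $\varpi$ tames $J'$ and represents $2\pi c_1(K)$.

\begin{lemma}\label{stein}
The class $c_1(K)|_{U_7}$ is torsion, and $U_7$ is a Stein domain.
\end{lemma}

\begin{proof}
The boundary $S^3/\Gamma$ of $U_7$ is strictly pseudoconvex by smooth convergence. By Proposition~\ref{lisca}, applied to $\varpi$, the intersection form of $U_7$ is negative definite. Let $\kappa=c_1(K)|_{U_7}$. Since $|\Gamma|\kappa$ lifts to an integral relative class, $\kappa^2\in|\Gamma|^{-1}\mZ$. Choose primitives $\lambda$ of $\varpi|_{\partial U_7}$ which converge as $j\to\infty$. Then
\[4\pi^2\kappa^2=\int_{U_7}\varpi^2-\int_{\partial U_7}\lambda\wedge\varpi .\]
Since $\varpi$ is bounded, the right side converges to the same expression on a ball in $\mC^2/\Gamma$, which is zero. So $\kappa^2=0$, and $\kappa$ is torsion.

Thus $\varpi$ is exact on $U_7$, and $U_7$ contains no compact curve. By Grauert's theorem, a strictly pseudoconvex domain without compact curves is Stein.
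\end{proof}

A Stein domain has no handles of index greater than two, so $\Gamma=\pi_1(\partial U_7)$ maps onto $\pi_1(U_7)$. The class $\kappa$ corresponds to a unique character of $\pi_1(U_7)$, whose pull-back to $\Gamma$ is $\det^{\pm1}$. For $t\le7$, let $\hat U_t\to U_t$ be the associated cyclic cover. These covers converge to the index one cover $\mC^2/\Gamma_0$, where $\Gamma_0=\Gamma\cap SU(2)$. Summing over the sheets shows that the Sobolev inequality for compactly supported functions holds uniformly on them.

Write $\mC^2/\Gamma_0=\{x_3^2=P_0(x_1,x_2)\}$. This is a rational double point, or a smooth point with $P_0=x_1$. Let $e_1,\dots,e_\mu$ be a monomial basis of the Jacobian algebra of $P_0$. Over a small bidisc, consider the surfaces
\[Y_t=\Big\{x_3^2=P_0+\sum t_le_l\Big\},\qquad t\in\mC^\mu .\]
We recognize $\hat U_7$ by the cut-off method of Tian \cite{Ti} and Donaldson--Sun \cite{DS}.

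\begin{proposition}\label{milnor}
There is a nowhere vanishing holomorphic $2$-form $\Theta$ on $\hat U_6$ which converges to $dz_1\wedge dz_2$. Moreover there are $t_j\to0$, an open set $V\subset\hat U_5$ containing $\hat U_c$, and a biholomorphism $V\to Y_{t_j}$. Away from the origin it converges smoothly to the identification of a neighborhood of $0\in\mC^2/\Gamma_0$ with $Y_0$.
\end{proposition}

\begin{proof}
Let $\sigma$ be a $\Gamma_0$-invariant holomorphic $2$-form on $\mC^2$. Cut it off to zero across $\delta\le|z|\le2\delta$, and let $\sigma'$ be the $(2,0)$-part of the resulting form on $\hat U_7$. Let $\Psi$ be a convex non-decreasing function of $|z|^2$ which is constant for $|z|\le\delta/2$ and equals $|z|^2$ for $|z|\ge\delta$. For large $j$ it is plurisubharmonic on $\hat U_7$. It is strictly so on the support of $\sigma'$, and
\[\limsup_{j\to\infty}\int|\db\sigma'|^2_{i\partial\db\Psi}\,dV_{i\partial\db\Psi}\le C\delta^2 .\]
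By H\"ormander's estimate for $(2,1)$-forms on a Stein manifold \cite[VIII.6.1]{Dem}, the form $\sigma'$ is within $C\delta$ in $L^2$ of a holomorphic form. Letting $\delta\to0$ slowly, we obtain holomorphic forms which converge to $\sigma$, smoothly on compact subsets of $0<|z|<7\rho$.

Apply this to $dz_1\wedge dz_2$ to get $\Theta$. Its zero set in $\hat U_6$ stays away from the boundary, so it is empty by Lemma~\ref{stein}. Apply it to $x_l\,dz_1\wedge dz_2$ and divide by $\Theta$. This gives holomorphic functions $x_l'$ on $\hat U_6$ converging to $x_l$. By the maximum principle they are uniformly small on $\hat U_\delta$ when $\delta$ is small.

Over a small fixed bidisc $\mathbb D$, the map $(x_1',x_2')$ is therefore proper and of degree two. It is finite because there are no compact curves. So $x_3'$ satisfies a monic quadratic equation over $\mathbb D$. The coefficients converge away from the origin, hence everywhere. After completing the square, we have a finite bimeromorphic map onto a surface $\{x_3^2=P_j\}$, with $P_j\to P_0$. This hypersurface is smooth outside a small neighborhood of the origin. Hence it is normal, and the map is an isomorphism.

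Choose a smaller closed bidisc which is privileged for the Jacobian ideal of $P_0$ \cite{Do}, and work with functions which are continuous on it and holomorphic inside. The map
\[(\mathbf g,t)\longmapsto P\circ\mathbf g-P_0-\sum t_le_l\]
depends holomorphically on $P,\mathbf g,t$. For $P=P_0$ it has surjective differential at $(\mathrm{id},0)$. So for $P=P_j$ it has a zero $(\mathbf g_j,t_j)$ which tends to $(\mathrm{id},0)$. The coordinate change $\mathbf g_j$, over a slightly smaller bidisc, gives the required biholomorphism.
\end{proof}

We now extend these local covers to a branched cover of $M$. Its branch curve must be holomorphic up to an error of order $\e$.

\begin{lemma}\label{section}
There is a section $s_j$ of $K^m$ such that, on each compact subset of $X_{\rm reg}$, we have $s_j\to s$ smoothly and $\db s_j=O(\e)$ with respect to $J$.
\end{lemma}

\begin{proof}
All norms in this proof are $L^2$ norms. We first claim that
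\begin{equation}\label{gap}
\|\alpha\|\le C(\|\db\alpha\|+\|\db^*\alpha\|)\qquad\text{for }\alpha\in\Omega^{0,p}(K^m),\ p=1,2 .
\end{equation}
For $p=2$ this follows from \eqref{BK} on $K^{m-1}$. For $p=1$, the operator $\sqrt2(\db+\db^*)$ agrees, up to a term of order zero and size $C\e$, with the Dirac operator on negative spinors with determinant $K^{2m-1}$. In the Lichnerowicz formula the scalar curvature contributes $-1$, and the anti-self-dual part of $F_K$ is $O(\e^2)$. The term $W^-$ has zero contraction with $\omega$, so \eqref{BK} gives $\|\nabla\alpha\|^2\ge(2m-1-o(1))\|\alpha\|^2$. This proves \eqref{gap}.

Cutting off $s$ near the singular points gives sections $s'\to s$ with $\|\db s'\|\to0$. By \eqref{gap} we can solve $(\db\db^*+\db^*\db)\alpha=\db s'$. Put $s_j=s'-\db^*\alpha$ and $\zeta=\db\alpha$. Then $\|s_j-s'\|+\|\zeta\|\to0$, and $\db s_j=\db^*\zeta$. This is an elliptic system, so $s_j\to s$ smoothly on compact subsets of $X_{\rm reg}$.

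The operator $\db^2$ has order one and coefficients $O(\e)$. By \eqref{BK} and \eqref{gap},
\[\|\db s_j\|^2=\langle\db^2s_j,\zeta\rangle\le C\e(\|s_j\|+\|\db s_j\|)\|\db s_j\| .\]
Thus $\|\zeta\|\le C\|\db s_j\|\le C\e$. Interior estimates for the elliptic equation $\db\db^*\zeta=\db^2s_j$ give $\zeta=O(\e)$ on compact subsets of $X_{\rm reg}$, and the lemma follows.
\end{proof}

The bundle $K^m$ is trivial on $U_7$, and $H^1(\partial U_7;\mZ)=0$. So we may change $s_j$ inside $U_7$ so that it has no zero there. Let
\[\pi:\hat M=\{u\in K: u^m=s_j\}\longrightarrow M\]
be the resulting branched cover. Over $U_7$ it is a disjoint union of copies of $\hat U_7$. We give $\hat M$ a metric which equals $\pi^*g$ over $U_{10}$ and converges smoothly elsewhere. We denote it again by $g$, and the notation $O(\cdot)$ refers to it.

Let $\hat X\to X$ be the cyclic cover defined in the same way by $s$. It has only rational double points. Let $Z$ be its minimal resolution, and fix a K\"ahler form $\omega_Z$ on $Z$.

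\begin{proposition}\label{model}
There is an almost complex structure $\hat J$ on $\hat M$, equal to $\pi^*J'$ over $U_{10}$, such that $d\pi\circ\hat J-J\circ d\pi=O(\e r^{1/2})$. There are diffeomorphisms $\hat M\cong Z$ under which
\begin{enumerate}
\item $\hat J$ converges in $C^\infty(Z)$ to the complex structure of $Z$, and $\|N(\hat J)\|_{C^k(Z)}\le C_k\e$;
\item the metrics $g$ converge smoothly away from the exceptional curves;
\item on $\hat U_5$ we have $|\Theta|_{\omega_Z}\ge c$ and $\|\Theta\|_{C^k(Z)}\le C_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The connection and $J$ define an almost complex structure on the total space of $K$. Near the ramification curve its Nijenhuis tensor is $O(\e)$. There the equation $u^m=s_j$ is uniformly transverse, and it is holomorphic up to $O(\e)$ by Lemma~\ref{section}. So a change of size $O(\e)$ in the ambient structure makes $\hat M$ an almost complex submanifold. Away from the ramification curve the induced structure is $\pi^*J+O(\e)$, and we patch it with $\pi^*J'$. This defines $\hat J$. Its Nijenhuis tensor is $O(\e)$ and vanishes over $U_8$.

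By the theorem of Brieskorn and Tyurina \cite{Br,Ty}, after a finite base change $b\mapsto t(b)$ the minimal resolutions $\tilde Y_b$ of the surfaces $Y_{t(b)}$ form a smooth family. The surface $Y_{t_j}\cong V$ of Proposition~\ref{milnor} is smooth, so it equals $\tilde Y_{b_j}$ for some $b_j\to0$. A $C^\infty$ trivialization of the family embeds a fixed neighborhood of the exceptional curves of $Z$ in $\hat M$, and the pulled back complex structures converge smoothly. Away from the exceptional curves we use the identifications given by the convergence of $\hat M$ to $\hat X$. On a shell in the overlap, the transition maps converge smoothly to the identity. So the two can be glued to diffeomorphisms satisfying (1) and (2).

The form $dx_1\wedge dx_2/x_3$ is a nowhere vanishing relative $2$-form on the family $\tilde Y_b$. Its ratio to $\Theta$ is a holomorphic unit, which is bounded above and below on the shell. The maximum principle and the Cauchy estimates give (3).
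\end{proof}

Near the exceptional curves the metrics $g$ and $\omega_Z$ are very far from each other. The next lemma is all that we need to compare them. From now on types refer to $\hat J$, and we omit $\pi^*$. Put $a_1=a^{1,0}$ and $\Omega_1=\Omega^{2,0}$. By \eqref{struct}, Lemma~\ref{est} and Proposition~\ref{model},
\begin{equation}\label{errors}
\begin{aligned}
a_1-a&=O(\e^2), &\qquad (da_1)^{1,1}&=O(\e^2r^{-1}),\\
\Omega_1-\Omega&=O(\e r^{1/2}), & d\Omega_1&=O(\e r^{-1/2}).
\end{aligned}
\end{equation}
On $\hat U_5$ write $\Theta=w\,\Omega_1$, where $w$ is a nowhere vanishing section of $K$. Since $d\Theta=0$, we have $(dw)^{0,1}=\gamma w$ with $|\gamma|\le C\e r^{-1/2}$.

\begin{lemma}\label{compare}
The following hold on $\hat U_5$.
\begin{enumerate}
\item $|w|\asymp1$. In particular the volume forms of $g$ and $\omega_Z$ are comparable.
\item $\int\varpi^{1,1}\wedge\omega_Z^{1,1}\le C$.
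\item For each $(1,1)$-form $\beta$ supported in $\hat U_2$, there is a function $v$ with compact support such that $\|\beta+i\partial\db v\|_{L^2(g)}\le C\|\beta\|_{C^2(Z)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d^c=i(\db-\partial)$. Since $\varpi$ is closed and uniformly tames $\hat J$, the operator
\[Lu=\varpi\wedge dd^cu=d(\varpi\wedge d^cu)\]
is in divergence form, with bounded coefficients, and is uniformly elliptic with respect to $g$. The same is true of its adjoint. So both satisfy Stampacchia's $L^\infty$ estimate \cite[Theorem 8.16]{GT} with uniform constants, since its proof uses only ellipticity and the Sobolev inequality.

(1) Write $dw=(du+i\vartheta)w$, with $u=\log|w|$ and $\vartheta$ real. Then $d\vartheta=-\varpi$ and $\vartheta=d^cu+\gamma'$, where $\gamma'=i(\bar\gamma-\gamma)$. Thus
\[Lu=-\varpi^2-d(\varpi\wedge\gamma').\]
The function $u$ is bounded on the boundary, and $\gamma'$ is bounded in $L^6$ by Lemma~\ref{scale}(3). Since $6>4$, the function $u$ is bounded. Both volume forms are therefore comparable to $\Theta\wedge\bar\Theta$.

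(2) The form $\varpi$ is exact and $\omega_Z$ is closed. So $\int\varpi\wedge\omega_Z$ equals a boundary integral $\int\lambda\wedge\omega_Z$. As the boundary is a rational homology sphere, $\lambda$ may be any primitive of $\varpi$ on it, and so this integral is bounded. It differs from the integral in (2) by $2\operatorname{Re}\int\varpi^{2,0}\wedge\omega_Z^{0,2}$. This is bounded too, because the $L^2$ norm of a $(2,0)$-form does not depend on the Hermitian metric.

(3) We may assume that $\beta$ is real and that $\|\beta\|_{C^2(Z)}=1$. Then $\pm\beta\le C\omega_Z^{1,1}$, so $\int|\varpi\wedge\beta|\le C$ by (2). Solve $\frac12Lv_0=-\varpi\wedge\beta$ with $v_0=0$ on the boundary. By duality with the $L^\infty$ estimate for the adjoint, $\|v_0\|_{L^1}\le C$. Outside $\hat U_2$ we have $Lv_0=0$, and the coefficients converge smoothly. So $v_0$ is bounded in $C^2$ on $\hat U_4\setminus\hat U_3$. Cut it off across this shell to get $v$, and put $\beta'=\beta+i\partial\db v$.

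The trace $\Lambda\beta'$ with respect to the Hermitian form $\varpi^{1,1}$ is bounded. In that metric, which is uniformly equivalent to $g$, we have
\[\int|\beta'|^2=\int(\Lambda\beta')^2-\int\beta'\wedge\beta' .\]
By Stokes' theorem, $\int\beta'\wedge\beta'=\int\beta\wedge\beta+2\int v\,i\partial\db\beta$. This is bounded by (1).
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that infinitely many $g_j$ are not K\"ahler, and carry out the construction above. For a tangent-valued $2$-form on $Z\cong\hat M$, let $\psi$ be its component in $\Omega^{0,2}(T^{1,0})$, and put
\[\ell(\psi)=\frac1\e\int a_1\wedge(\psi\lrcorner\,\Omega_1).\]
We show that these functionals have the properties excluded by Theorem~\ref{kur}. On $\hat U_5$ the integrand is $\theta\wedge(\psi\lrcorner\,\Theta)$, where $\theta=\e^{-1}a_1/w$ is an ordinary $(1,0)$-form. By \eqref{errors} and Lemma~\ref{compare}(1), we have $|\theta|_g\le C$ and $|\db\theta|_g\le C\e r^{-1}$. Hence
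\begin{equation}\label{theta}
i\theta\wedge\bar\theta\le C\varpi^{1,1},\qquad\|\db\theta\|_{L^2(g)}\le C\e .
\end{equation}

First, $\ell$ is bounded on $C^0(Z)$. Indeed, by \eqref{theta} and Lemma~\ref{compare}(2), the form $\theta$ is bounded in $L^2(\omega_Z)$. Outside $\hat U_1$ the two metrics are uniformly equivalent.

Next we evaluate $\ell$ on $N=N(\hat J)$. Up to a universal constant, $N\lrcorner\,\Omega_1=(d\Omega_1)^{1,2}$. So $\e\,\ell(N)$ is a fixed non-zero multiple of
\[\int a_1\wedge d\Omega_1=m\int_Ma\wedge d\Omega+\int(a_1-a)\wedge d\Omega_1+\int da\wedge(\Omega_1-\Omega).\]
The second term on the right is at most $C\e^3$ by \eqref{errors}. Since $\Omega^2=\Omega_1^2=0$, we have
\[\Omega\wedge(\Omega_1-\Omega)=-\tfrac12(\Omega_1-\Omega)^2=O(\e^2).\]
As $da=q\Omega+c_0h\bar\Omega$ with $q=O(\e)$ and $h=O(\e^2)$, the third term is also at most $C\e^3$. By Lemma~\ref{est}, we get $|\ell(N)|\ge c\e$.

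Finally, let $\dot N$ be the variation of $N$ in a direction $\xi\in\Omega^{0,1}(T^{1,0})$ with $\|\xi\|_{C^2(Z)}\le1$. We claim that $|\ell(\dot N)|\le C\e$. Using a fixed cut-off function, it is enough to treat two cases. In both we omit universal constants.

Suppose that $\xi$ vanishes on all copies of $\hat U_1$. Differentiate the identity $N\lrcorner\,\Omega_1=(d\Omega_1)^{1,2}$, varying $\Omega_1$ so that it remains of type $(2,0)$. This gives
\[|\dot N\lrcorner\,\Omega_1-(d(\xi\lrcorner\,\Omega_1))^{1,2}|\le C|\xi|(|N|+|d\Omega_1|)\le C\e .\]
Integrating by parts and using \eqref{errors}, we get
\[|\ell(\dot N)|\le\frac1\e\Big|\int(da_1)^{1,1}\wedge(\xi\lrcorner\,\Omega_1)\Big|+C\e\le C\e .\]

Suppose instead that $\xi$ is supported in a copy of $\hat U_2$. There $\hat J$ is integrable, so $\dot N=\db\xi$. The $(1,1)$-form $\beta=\xi\lrcorner\,\Theta$ is bounded in $C^2(Z)$. With $v$ as in Lemma~\ref{compare}(3), Stokes' theorem and \eqref{theta} give
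\[|\ell(\dot N)|=\Big|\int\theta\wedge\db\beta\Big|=\Big|\int\db\theta\wedge(\beta+i\partial\db v)\Big|\le C\e .\]

This proves the claim. In view of Proposition~\ref{model}(1), we have contradicted Theorem~\ref{kur}. Hence $\e_j=0$, and $(g_j,J)$ is K\"ahler, for all large $j$. The last assertion of the theorem now follows from Proposition~\ref{kahler}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Each chain in $E(n)$ consists of a section $C_{n-3}$ of square $-n$ followed by $(-2)$-curves $C_{n-4},\dots,C_1$. Contract $k$ of the chains, where $k=1$ or $2$. The canonical class of the resulting surface pulls back to $(n-2)F$, where $F$ is a fiber, plus the divisor $\sum_l\frac l{n-2}C_l$ for each contracted chain. This class is nef and has square $k(n-3)$. The other curves orthogonal to it are $(-2)$-curves disjoint from the contracted chains. So the canonical models have singularities of class $T$, with $\chi(\mathcal O)=n$, and their $K^2$ equals $2\chi+3\tau$ of $Y(n)$ and $H(n)$, respectively.

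A $\mQ$-Gorenstein smoothing of $\bar Y_n$ would be a minimal surface of general type with $K^2=n-3<2\chi(\mathcal O)-6$. This is impossible by the Noether inequality. On the other hand, taking the relative canonical model of the smoothing in \cite{LP} shows that $\bar X_n$ is a limit of canonical models of surfaces diffeomorphic to $H(n)$. By Horikawa's classification \cite{Ho}, the general member of each component of their moduli space has ample canonical class. So $\bar X_n$ has a $\mQ$-Gorenstein smoothing with fiber $H(n)$. Now apply Theorem~\ref{main} and Proposition~\ref{kahler}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
By Taubes' theorem \cite{Ta}, the Seiberg--Witten equations for the canonical spin$^c$ structure have a solution for the metric $g$. As in \cite{Le}, its spinor $\Phi$ satisfies
\[|\Phi|^2\le4,\qquad4\int|\nabla\Phi|^2=\int|\Phi|^2(4-|\Phi|^2),\qquad\int|\Phi|^4\ge32\pi^2c_1^2(M).\]
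In particular $\Vol\ge2\pi^2c_1^2$. Also $c_1^2=2\chi+3\tau\ge1$ by \eqref{weitz}.

Suppose that there are non-K\"ahler examples $(M_j,g_j)$ of diameter at most $D$ with $\Vol-2\pi^2c_1^2\to0$. By Proposition~\ref{conv} we may assume that they converge to an oriented Einstein orbifold $X$, and that $c_1^2(M_j)$ is constant. The relations above show that $|\Phi|^2\to4$ and $\nabla\Phi\to0$ in $L^2$. So a subsequence of the self-dual forms associated with $\Phi$ converges to a non-zero parallel form on $X_{\rm reg}$. This form extends over the orbifold charts. Hence $X$ is a K\"ahler--Einstein orbifold with ample canonical class, and
\[K_X^2=\Vol(X)/2\pi^2=c_1^2(M_j).\]
By Theorem~\ref{main}, $g_j$ is K\"ahler for large $j$, which is a contradiction.
\end{proof}

\end{document}
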